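\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\One}[1]{\mathbf{1}_{#1}}
\newcommand{\fd}{f_{\downarrow}}
\DeclareMathOperator{\LIS}{LIS}

\title{\textsc{The longest increasing subsequences of skew Brownian permutons}}
\author{Claude}
\date{Autonomous unpublished manuscript}

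\begin{document}

\maketitle

\begin{abstract}
We study the longest increasing subsequence (LIS) of a permutation of size $n$ sampled from the skew Brownian permuton with parameters $(\rho,q)\in(-1,1)\times(0,1)$.
We first show that the LIS equals $n^{\alpha(\rho,q)}$ up to polylogarithmic factors, where $\alpha(\rho,q)\in[1/2,1)$ is continuous, non-decreasing in $\rho$ and non-increasing in $q$.
This proves a conjecture of Borga, Da Silva and Gwynne throughout this range of parameters.
We then compute the exponent on a curve: if $q/(1-q)=-2\rho$, then $\alpha(\rho,q)=\pi/(2\arccos\rho)$.
This gives $3/4$ for the Baxter permuton and $0.8787\ldots$ for the strong-Baxter permuton.
Both results come from a comparison between permuton samples and discrete models, which also shows that the exponent is universal.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Increasing subsequences and permuton samples}

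For a permutation $\sigma$, let $\LIS(\sigma)$ be the largest $\ell$ for which there are $i_1<\dots<i_\ell$ with $\sigma(i_1)<\dots<\sigma(i_\ell)$.
For a uniform permutation of size $n$, this is asymptotic to $2\sqrt n$ \cite{LS77,VK77}.

A \emph{permuton} is a probability measure $\mu$ on $[0,1]^2$ with uniform marginals.
Its \emph{sample} of size $n$ is the permutation recording the relative positions of $n$ independent points of law $\mu$.
If $\mu$ has a regular density, the LIS of its samples is again of order $\sqrt n$ \cite{DZ95}, while unbounded densities can produce larger powers of $n$ \cite{Dub23}.
Recently, Borga and Dubach \cite{BD26} found the growth rate of the LIS of Luce permutations with monotone weights.
They also showed that, for regular weights, the discrete model and the samples of its limit permuton have the same growth rate.
They stress that permuton convergence alone does not imply such a statement, and that some additional regularity is needed.

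In this paper we address the same two questions, the growth rate and the comparison with discrete models, for the random fractal permutons that arise as limits of pattern-avoiding permutations.

\subsection{The skew Brownian permutons}
\label{sec: permutons}

We recall the construction of Borga \cite{Bor23}, which extends that of Borga and Maazoun \cite{BM22}.
Fix $\rho\in(-1,1)$ and $q\in(0,1)$.
Let $(\cX,\cY)$ be a pair of standard Brownian motions with correlation $\rho$.
For $u\ge0$, consider the equation
\begin{equation}\label{eq: SDE}
 \mathrm d\cZ^u_t=\One{\cZ^u_t>0}\,\mathrm d\cY_t-\One{\cZ^u_t\le0}\,\mathrm d\cX_t+(2q-1)\,\mathrm d\mathcal L^u_t
 \quad\text{for } t\ge u,\qquad \cZ^u_u=0,
\end{equation}
where $\mathcal L^u$ is the symmetric local time of $\cZ^u$ at $0$.
By Tanaka's formula, the change of scale $\cM=(1-q)\cZ^+-q\cZ^-$ turns \eqref{eq: SDE} into
\begin{equation}\label{eq: SDE natural}
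 \mathrm d\cM_t=(1-q)\One{\cM_t>0}\,\mathrm d\cY_t-q\One{\cM_t\le0}\,\mathrm d\cX_t .
\end{equation}
We use the following facts from \cite{Bor23}; for the uniqueness statement, see also \cite{FIKP13}.
\begin{enumerate}[label=(F\arabic*)]
\item Pathwise uniqueness and strong existence hold for \eqref{eq: SDE} and \eqref{eq: SDE natural}, from any initial value. The solution of \eqref{eq: SDE} is a skew Brownian motion with parameter $q$.
\item Replace $(\cX,\cY)$ by a Brownian excursion of correlation $\rho$ and duration $1$ in the quadrant. By absolute continuity, the same functional of the increments defines $\cZ^u_t$ for $0<u\le t<1$. There is a random permuton $\mu_{\rho,q}$, the \emph{skew Brownian permuton}, whose sample $\sigma_n$ is obtained as follows. If $U_1<\dots<U_n$ are the order statistics of i.i.d.\ uniform variables independent of the excursion, then for $i<j$,
\[
 \sigma_n(i)<\sigma_n(j)\quad\Longleftrightarrow\quad \cZ^{U_i}_{U_j}<0 .
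\]
\end{enumerate}

This family contains the limits of uniform Baxter permutations \cite{BM22} and of uniform semi-Baxter and strong-Baxter permutations \cite{Bor22}.
It can also be built from Liouville quantum gravity (LQG) with parameter $\gamma\in(0,2)$, where $\rho=-\cos(\pi\gamma^2/4)$.
The boundary case $\rho=1$ corresponds to the Brownian separable permutons.

Borga, Gwynne and Sun \cite{BGS22} proved that $\LIS(\sigma_n)=o(n)$.
Borga, Da Silva and Gwynne \cite[Conjecture~1.7]{BDG24} conjectured that $\LIS(\sigma_n)$ has a growth exponent, and that this exponent is continuous, non-increasing in $q$ and non-decreasing in $\rho$.
For $\rho=1$, where the samples are encoded by trees, the exponent and the scaling limit were found in \cite{ABBDS25}.
On the discrete side, Borga and Gwynne \cite{BG25} obtained the exponent $3/4$ for longest directed paths in bipolar-oriented triangulations, which correspond to $(\rho,q)=(-1/2,1/2)$.
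A recent work on the LIS of Baxter permutations is cited in \cite{BD26}; we have not been able to consult it, and we make no claim about that discrete model.

\subsection{Main results and outline}

Our first result settles the conjecture of \cite{BDG24} for all $\rho\in(-1,1)$.

\begin{theorem}\label{th: main}
There is a function $\alpha:(-1,1)\times(0,1)\to[1/2,1)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $\sigma_n$ is a sample of $\mu_{\rho,q}$, then for $n$ large enough, with probability at least $1-3n^{-2}$,
\[
 (\log n)^{-45}\,n^{\alpha(\rho,q)}\le \LIS(\sigma_n)\le(\log n)^{45}\,n^{\alpha(\rho,q)} .
\]
\item The function $\alpha$ is continuous, non-decreasing in $\rho$ and non-increasing in $q$.
\end{enumerate}
\end{theorem}

Our second result gives the exponent on a curve, along which it takes every value in $(1/2,1)$.

\begin{theorem}\label{th: exact}
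If $\rho\in(-1,0)$ and $\dfrac{q}{1-q}=-2\rho$, then
\[
 \alpha(\rho,q)=\frac{\pi}{2\arccos\rho}=\frac{2}{4-\gamma^2},
 \qquad\text{where } \rho=-\cos(\pi\gamma^2/4).
\]
\end{theorem}

Here are some consequences.
\begin{itemize}
\item The Baxter permuton $\mu_{-1/2,1/2}$ has exponent $3/4$.
\item The parameters of the strong-Baxter permuton are the real roots of $1+6\rho+8\rho^2+8\rho^3$ and $1-6q+11q^2-7q^3$ \cite{Bor22}. The substitution $\rho=-q/(2-2q)$ turns the first equation into the second. Hence this permuton lies on the curve, and its exponent is $\pi/(2\arccos\rho)=0.8787\ldots$
\item By monotonicity, if $\rho<0$ and $q<2/3$, then $\alpha(\rho,q)$ lies between $\pi/(2\arccos\rho)$ and $\pi/(2\arccos\frac{-q}{2-2q})$. For the semi-Baxter permuton, where $\rho=-\cos(\pi/5)$ and $q=1/2$, we get $5/8\le\alpha\le3/4$.
\end{itemize}

In Section~\ref{sec: discrete} we introduce a class of discrete analogues of \eqref{eq: SDE}, which we call \emph{admissible models}.
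Each has parameters $(\rho,q)$ and produces a random permutation $\tau_n$ of size $n$.
They all share the exponent of the corresponding permuton.

\begin{theorem}\label{th: universal}
Consider an admissible model with parameters $(\rho,q)$, and let $\varepsilon\in(0,1)$. For $n$ large enough,
\[
 \bP\big(n^{\alpha(\rho,q)-\varepsilon}\le\LIS(\tau_n)\le n^{\alpha(\rho,q)+\varepsilon}\big)\ge1-\exp(-n^{\varepsilon/3}).
\]
\end{theorem}

Together with Theorem~\ref{th: exact}, this gives the exponent $2/(4-\gamma^2)$ for longest directed paths in face-weighted bipolar-oriented planar maps, for all $\gamma\in(0,\sqrt2)$; see Remark~\ref{rem: maps}.

Theorems~\ref{th: main} and~\ref{th: universal} are proved in Section~\ref{sec: growth}.
As in \cite{BD26}, we cut the positions into pieces, bound the LIS from above by adding their contributions, and bound it from below by concatenating increasing subsequences.
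The regularity property that makes these bounds match is Proposition~\ref{prop: rectangles}: any rectangle of the diagram that meets many pieces contains a whole piece.

Theorem~\ref{th: exact} is proved in Section~\ref{sec: exact}, where it suffices to solve one model for each $\rho$.
We use a stationary height function, in the tradition of \cite{AD95}.
Two ideas in that section are due to Borga and Gwynne \cite{BG25}, who treated uniform triangulations: that such a function has independent increments, and that one step of the dynamics gives equations for their laws.
They obtain independence by cutting along geodesics, and use a reflection symmetry to find the tails.
We construct the stationary law by a fixed point argument, and find its tails by a complex-analytic argument that needs no symmetry.

\subsection{Notation}

We write $[n]=\{1,\dots,n\}$ and $x^\pm=\max(\pm x,0)$.
Intervals of discrete times or positions are understood as sets of integers.
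The constants $c,C\in(0,\infty)$ may depend on the model and may change from line to line.
We write $u\asymp v$ if $cv\le u\le Cv$.
An order relation between two sets means that it holds between all their elements.

\subsection{Discussion and open questions}

\paragraph{Planar maps.}
Undirected distances in many planar map models can be compared by strongly coupling their encoding walks \cite{GHS20}.
This does not seem to work here, since the parameter $q$ is not visible in the encoding walk.
Our comparison uses only a qualitative invariance principle.
Directed versions of the LQG metric and their expected exponents are discussed in \cite{BG25,BGW26}, and we claim no priority for the value $2/(4-\gamma^2)$ as a prediction.

\paragraph{What remains open.}
We have no formula for $\alpha$ away from the curve of Theorem~\ref{th: exact}.
We do not treat continuity at $\rho=\pm1$, which is also part of the conjecture in \cite{BDG24}.
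We expect $\LIS(\sigma_n)/n^{\alpha}$ to converge, as it does for $\rho=1$.
Finally, admissible models have bounded jumps, so Theorem~\ref{th: universal} does not cover uniform strong-Baxter permutations themselves.

\section{The discrete models}
\label{sec: discrete}

\subsection{Definition and examples}

The following framework extends the coalescent-walk processes of \cite{BM22,Bor22}.
A \emph{step} is a non-decreasing map $f:\bZ\to\bZ$ for which there are integers $x(f),y(f)$ such that $f(z)=z-x(f)$ near $-\infty$ and $f(z)=z+y(f)$ near $+\infty$.
Its \emph{dual} is the step $f^*$ defined by
\[
 f(z)+z'\ge0\quad\Longleftrightarrow\quad z+f^*(z')\ge0 .
\]
A random step $f$ taking finitely many values is \emph{regular}, with parameters $(\rho,q)\in(-1,1)\times(0,1)$, if the following conditions hold.
\begin{enumerate}[label=(R\arabic*)]
\item The variables $x(f),y(f)$ are centered, with standard deviations $\varsigma_x,\varsigma_y>0$ and correlation $\rho$.
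\item There is a strictly increasing $S:\bZ\to\bR$ with $S(0)=0$ and $\bE[S(f(z))]=S(z)$ for all $z$, whose increments $S(z)-S(z-1)$ tend to $(1-q)/\varsigma_y$ at $+\infty$ and to $q/\varsigma_x$ at $-\infty$.
\item Any two integers are mapped to a common value by some composition of possible values of $f$, and no integer is almost surely fixed by $f$.
\end{enumerate}
An \emph{admissible model} with parameters $(\rho,q)$ is the law of a regular step $f$ with these parameters such that $f^*$ is also regular, with some parameters.

Given an admissible model, let $(f_t)_{t\in\bZ}$ be i.i.d.\ copies of $f$. For $s\le t$, set
\[
 \Phi_{s,t}=f_t\circ\dots\circ f_{s+1},\qquad Z^s_t=\Phi_{s,t}(0).
\]
We call $t\mapsto\Phi_{s,t}(z)$ a \emph{line}. Lines never cross, and two lines that meet stay together.
The \emph{driving walk} $(X_t,Y_t)$ starts from $0$ and has increments $(x(f_t),y(f_t))$.

For $s<t$, write $s\lhd t$ if $Z^s_t<0$, and $t\lhd s$ otherwise.
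Let $r<s<t$. If $Z^r_s$ and $Z^s_t$ are both negative, or both non-negative, then by monotonicity so is $Z^r_t$.
Thus $\lhd$ has no cycle of length three, and is a total order.
We let $\tau_n(t)$ be the rank of $t$ in $([n],\lhd)$.
We write $s\prec t$ if $s<t$ and $s\lhd t$, and call a $\prec$-increasing sequence a \emph{chain}.
Let $\Lambda(I)$ be the maximal length of a chain in $I\subset\bZ$, and
\[
 \Lambda_n=\Lambda([n])=\LIS(\tau_n),\qquad\lambda(n)=\bE[\Lambda_n].
\]
The function $\lambda$ is non-decreasing and subadditive.

Iterating the definition of the dual gives
\begin{equation}\label{eq: duality}
 \Phi_{s,t}(z)+z'\ge0\quad\Longleftrightarrow\quad z+f^*_{s+1}\circ\dots\circ f^*_t(z')\ge0 .
\end{equation}
Take $z=z'=0$. If $\lhd^*$ is the order built from the steps $(f^*_{1-t})_{t\in\bZ}$, we get that $s\lhd t$ if and only if $-t\lhd^*-s$.
So reversing both orders $<$ and $\lhd$ produces the dual model, which is admissible because $f^{**}=f$.

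\begin{example}[Skew walks]\label{ex: skew}
Fix $(\rho,q)\in(-1,1)\times(0,1)$. Choose $(x,y)\in\{-1,1\}^2$ with probability $(1+\rho xy)/4$, and toss an independent coin that shows heads with probability $q$. Set
\[
 f(z)=z-x\ \text{ for } z<0,\qquad f(z)=z+y\ \text{ for } z>0,\qquad
 f(0)=\begin{cases}y^+&\text{on heads},\\-x^+&\text{on tails}.\end{cases}
\]
Then (R2) holds with $S(z)=(1-q)z^+-qz^-$.
The step with $x=y=-1$ fixes $0$ and moves every other integer towards $0$, and (R3) follows.

A dual line moves as a simple random walk, except that it jumps from $0$ to $-1$ with probability $(1-q)/2$ and from $-1$ to $0$ with probability $q/2$, staying put with the remaining probability.
So (R2) holds for $f^*$, with increments $S(z)-S(z-1)$ equal to $q$, $1$, $1-q$ for $z<0$, $z=0$, $z>0$ respectively.
The dual of the step with $x=y=1$ and heads is the contracting step above, and (R3) follows again.
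Hence the model is admissible, with parameters $(\rho,q)$.
\end{example}

\begin{example}[Bipolar models]\label{ex: bipolar}
As in \cite{BM22}, consider the steps $\fd(z)=z-1$ and, for $i,j\ge0$,
\[
 f_{i,j}(z)=\begin{cases}z+i&\text{if } z<-i,\\ j&\text{if } -i\le z\le0,\\ z+j&\text{if } z>0.\end{cases}
\]
Their driving increments are $(1,-1)$ and $(-i,j)$, and $\fd^*=\fd$, $f_{i,j}^*=f_{j,i}$.
Give them probabilities $p>0$ and $p_{i,j}$, finitely many of them non-zero, with $\sum ip_{i,j}=\sum jp_{i,j}=p$. Assume that $p_{i,j}>0$ for some $i\ne j$.
Then (R1) holds with $\rho\in(-1,0)$, and
\begin{equation}\label{eq: covariances}
 \varsigma_x^2=\sum i(i+1)p_{i,j},\qquad\varsigma_y^2=\sum j(j+1)p_{i,j},\qquad-\rho\varsigma_x\varsigma_y=\sum(i+1)jp_{i,j}.
\end{equation}

For (R3), note that $\fd$ has no fixed point, and pick $i\ge1$ and $j$ with $p_{i,j}>0$.
Iterating $f_{i,j}$ makes two distinct integers non-negative. If they are still distinct, a power of $\fd$ brings the smaller one to $-1$, and then $f_{i,j}$ reduces their distance by one. We repeat until they meet.

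For (R2), we look for a harmonic function whose increments $S(z)-S(z-1)$ equal $1$ for $z\ge0$ and $u_n$ for $z=-n\le0$.
Harmonicity is automatic at $z\ge0$. At $z=-n$ it is the renewal equation
\[
 u_n=g_n+\sum_{l=1}^nr_lu_{n-l},\qquad\text{where}\quad r_l=\frac1p\sum_{i\ge l,\ j\ge0}p_{i,j},\quad g_n=\frac1p\sum_{i\ge n,\ j\ge0}jp_{i,j}.
\]
Here $g_0=1$, $r_1>0$ and $\sum_{l\ge1} r_l=1$.
So $u_n>0$, and by the renewal theorem and \eqref{eq: covariances}, $u_n$ tends to $\sum_{l\ge0} g_l/\sum_{l\ge1} lr_l=-2\rho\varsigma_y/\varsigma_x$.
After multiplying $S$ by $(1-q)/\varsigma_y$, we obtain (R2) with
\begin{equation}\label{eq: curve}
 q/(1-q)=-2\rho .
\end{equation}
The dual is again a bipolar model, so bipolar models are admissible.
\end{example}

\begin{remark}\label{rem: maps}
Under the bijection of \cite{KMSW19}, the driving walk of Example~\ref{ex: bipolar} encodes a bipolar-oriented planar map. Times correspond to edges, and $f_{i,j}$ to a face whose two sides have $i+1$ and $j+1$ edges.
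The LIS is then the length of the longest directed path; see \cite{BBF10,BM22}.
Finite maps are obtained by conditioning the walk to stay in a quadrant and to have given endpoints.
The conclusion of Theorem~\ref{th: universal} survives any conditioning of polynomial probability, which is the usual situation \cite{DW15,BFR20}.
For such maps with $n$ edges, the longest directed path therefore has length $n^{2/(4-\gamma^2)+o(1)}$.
For instance, uniform bipolar-oriented $d$-angulations have $\rho=-1/2$, hence exponent $3/4$, for every $d\ge3$.
\end{remark}

\subsection{Basic estimates}

Fix an admissible model.
Choose $r_0\ge1$ such that every possible step moves each integer by at most $r_0$, and is a translation on each side of $[-r_0,r_0]$.
If $Z$ is a line, then $S(Z)$ is a martingale with bounded increments.
The next lemma is proved in the appendix.

\begin{lemma}[Invariance principle]\label{lem: invariance}
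Consider a fixed number of lines, the $i$-th one started from $z_i=z_i(m)$ at time $s_i=s_i(m)\ge0$, and held constant before that time.
Assume that $s_i/m\to u_i$ and $S(z_i)/\sqrt m\to v_i$ as $m\to\infty$.
Then the processes $t\mapsto S(\Phi_{s_i,\lfloor mt\rfloor}(z_i))/\sqrt m$ converge jointly in law, locally uniformly, to the solutions of \eqref{eq: SDE natural} started from $v_i$ at time $u_i$ and driven by the same $(\cX,\cY)$.
\end{lemma}

\begin{lemma}\label{lem: displacement}
For all $m,K\ge1$, with probability at least $1-Ce^{-cK^2/m}$, we have $|\Phi_{s,t}(z)-z|\le K$ for all $z\in\bZ$ and $0\le s\le t\le m$.
\end{lemma}

\begin{proof}
Before its first visit to $[-r_0,r_0]$ in $[s,t]$, and after it last leaves this interval, a line follows the increments of $-X$ or of $Y$.
Its displacement is thus at most $3r_0+4\max_{u\le m}\max(|X_u|,|Y_u|)$.
We conclude by Hoeffding's maximal inequality.
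\end{proof}

\begin{lemma}\label{lem: concentration}
For all positive integers $n,j,\ell$, we have $\bP(\Lambda_n\ge j\ell)\le\bP(\Lambda_n\ge\ell)^j$.
Moreover, there is an absolute constant $c_0>0$ such that, for $k\in[n]$,
\[
 \bP\big(\Lambda_n\ge\lambda(n)/2\big)\ge c_0
 \qquad\text{and}\qquad
 \bP\Big(\frac{\lambda(n)}{4k}\le\Lambda_n\le3k\lambda(n)\Big)\ge1-2e^{-c_0k}.
\]
\end{lemma}

\begin{proof}
Let $T_0=0$, and let $T_{i+1}$ be the first $t$ such that $(T_i,t]$ contains a chain of length $\ell$.
If $\Lambda_n\ge j\ell$, then $T_j\le n$. The first claim follows from the strong Markov property.

With $\ell=\lceil2\lambda(n)\rceil$ and Markov's inequality, we get $\bP(\Lambda_n\ge3j\lambda(n))\le2^{-j}$ for all $j$.
Hence $\bE[\Lambda_n^2]\le C\lambda(n)^2$, and the second claim follows from the Paley--Zygmund inequality.
Finally, $[n]$ contains $k$ disjoint intervals of length $\lfloor n/k\rfloor$, and $\lambda(\lfloor n/k\rfloor)\ge\lambda(n)/(2k)$ by subadditivity.
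By independence, $\bP(\Lambda_n<\lambda(n)/(4k))\le(1-c_0)^k$.
\end{proof}

\begin{lemma}[Coalescence]\label{lem: coalescence}
For all $m,K\ge1$, the map $\Phi_{0,m}$ is constant on $[-K,K]$ with probability at least $1-C(K^2/m)^{1/4}$.
\end{lemma}

\begin{proof}
Let $Z\le Z'$ be the lines started at time $0$ from $z<z'$, and let $T$ be their meeting time.
By monotonicity and Markov's inequality, it suffices to show that
\begin{equation}\label{eq: meeting}
 \bE[T^{1/4}]\le C(1+|z|+|z'|)^{1/2}.
\end{equation}
The gap $G=S(Z')-S(Z)$ is a non-negative martingale, whose non-zero values are bounded away from $0$.
We claim that there are $\eta>0$ and $C_0\ge1$ such that, if $|z|\le r_0$ and $G_0=g$, then
\begin{equation}\label{eq: contraction}
 \bE\Big[\sqrt{G_{\lceil C_0g^2\rceil}}\Big]\le(1-\eta)\sqrt g .
\end{equation}
Let $g\to\infty$. By Lemma~\ref{lem: invariance}, $G_{\lceil g^2\rceil}/g$ converges in law to $\cM'_1-\cM_1$, where $\cM,\cM'$ solve \eqref{eq: SDE natural} from $0$ and $1$.
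This limit has mean $1$ and variance
\[
 \big((1-q)^2+q^2+2\rho q(1-q)\big)\int_0^1\bP(\cM_t\le0<\cM'_t)\,\mathrm dt>0 .
\]
By uniform integrability and strict concavity, \eqref{eq: contraction} holds with $C_0=1$ for all large $g$.
Finitely many pairs $(z,z')$ remain. For each, (R3) shows that $G$ vanishes at some fixed time with positive probability, so strict concavity applies again.
Since $\sqrt G$ is a supermartingale, we may increase $C_0$ freely, and the claim follows.

Let $T_0$ be the first time at which $|Z|\le r_0$.
Given $T_i$, set $g_i=G_{T_i}$, and let $T_{i+1}$ be the first time $t\ge T_i+\lceil C_0g_i^2\rceil$ at which $|Z_t|\le r_0$.
Outside $[-r_0,r_0]$, the line $Z$ is a centered random walk with bounded jumps, and it cannot jump over this interval.
So $\bP(T_0>t)\le C(1+|z|)/\sqrt t$, and $\bE[T_0^{1/4}]\le C(1+|z|)^{1/2}$.
If $g_i>0$, we apply this bound at time $T_i+\lceil C_0g_i^2\rceil$, when $|Z|$ has conditional mean at most $Cg_i$. If $g_i=0$, then $T_{i+1}=T_i$. Together with \eqref{eq: contraction} and optional stopping, this gives
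\[
 \bE\big[(T_{i+1}-T_i)^{1/4}\big]\le C\,\bE[\sqrt{g_i}]\le C(1-\eta)^i\sqrt{G_0}.
\]
In particular $g_i=0$ eventually, so $T\le\sup_iT_i$. Summing over $i$ proves \eqref{eq: meeting}.
\end{proof}

\section{The growth exponent of the LIS}
\label{sec: growth}

\subsection{A regularity property for rectangles}

We first show that a line close to $0$ has a positive chance of absorbing all the lines started in a long interval.

\begin{lemma}\label{lem: absorb}
There is $\delta>0$ such that the following holds for all large $m$ and all $|z|\le r_0$, with $Z_t=\Phi_{0,t}(z)$.
With probability at least $\delta$, there is an interval $I\subset[m]$ with at least $\delta m$ elements such that
\[
 Z_s<0\quad\text{and}\quad Z^s_m=Z_m\qquad\text{for all } s\in I.
\]
The same holds with $Z_s>0$ in place of $Z_s<0$.
\end{lemma}

\begin{proof}
Let $I=(j,2j]$. By Lemma~\ref{lem: invariance} and (F1), there is $c_1>0$ such that, for all large $j$, the line $Z$ has the prescribed sign on $I$ with probability at least $2c_1$.
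By Lemma~\ref{lem: displacement}, there is $C_1$ such that, with probability at least $1-c_1$, the lines $Z$ and $Z^s$, $s\in I$, all lie in $[-C_1\sqrt j,C_1\sqrt j]$ at time $2j$.
Now take $j=\lceil\varepsilon m\rceil$. If $\varepsilon>0$ is small enough, Lemma~\ref{lem: coalescence} shows that the independent map $\Phi_{2j,m}$ is constant on this interval with probability at least $1/2$.
\end{proof}

For integers $N,m\ge1$, we cut $[Nm]$ into the $N$ \emph{cells} $((j-1)m,jm]$, $j\in[N]$. Unless otherwise stated, for the rest of Section~\ref{sec: growth} we set
\[
 k=\lceil\log^2N\rceil .
\]
A \emph{rectangle} is the intersection of an interval of $([Nm],<)$ with an interval of $([Nm],\lhd)$.
It is essential that the next bound does not depend on $m$.

\begin{proposition}\label{prop: rectangles}
For all large $N$ and all $m\ge1$, with probability at least $1-e^{-ck}$, every rectangle that meets more than $22k^2$ cells contains a cell.
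\end{proposition}

\begin{proof}
Call the last element of each cell a \emph{marker}, and call a union of consecutive cells a \emph{block}.
A cell is \emph{split} by a time $w$ outside it if it has elements on both sides of $w$ for $\lhd$.

\medskip\noindent\textbf{1. The good event.}
Fix a block $I$ and a time $w\notin I$. We claim that the following holds with probability at least $1-2(1-\delta)^k$.
\begin{itemize}
\item[$(*)$] Apart from at most $k(k+1)$ exceptional cells, if a cell $B\subset I$ is split by $w$ and $t\in B$, then some cell of $I$ lies strictly between $w$ and $t$ for $\lhd$.
\end{itemize}
This property is invariant under reversing both orders. Choosing $\delta$ so that Lemma~\ref{lem: absorb} also holds for the dual model, we may therefore assume that $w<\min I$.

Let $T_1$ be the first time $t\ge\min I$ with $|Z^w_t|\le r_0$, and let $T_{i+1}$ be the first such time $t\ge T_i+km$.
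These times are almost surely finite.
For the moment, extend the grid of cells to all of $\bZ$.
At each of the times $T_1,\dots,T_k$, we apply Lemma~\ref{lem: absorb} with $km$ in place of $m$.
For large $N$ we have $\delta km\ge2m$, so the interval given by that lemma contains a cell.
By the strong Markov property, outside an event of probability $2(1-\delta)^k$, there are cells $B^-,B^+\subset(T_1,T_k+km]$ such that
\begin{equation}\label{eq: two cells}
 B^-\lhd w\lhd B^+\qquad\text{and}\qquad Z^s_t=Z^w_t\quad\text{for all } s\in B^-\cup B^+,\ t\ge T_k+km .
\end{equation}
Declare a cell exceptional if it meets one of the intervals $[T_i,T_i+km]$, $i\in[k]$.
If $B\subset I$ is split by $w$, then $Z^w$ visits $[-r_0,r_0]$ during $B$.
If $B$ is not exceptional, it must then lie after $T_k+km$, and in particular $B^\pm\subset I$.
By \eqref{eq: two cells}, any $t\in B$ compares with $B^\pm$ as it does with $w$.
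So either $w\lhd B^+\lhd t$ or $t\lhd B^-\lhd w$, which proves the claim.

There are at most $N^3$ pairs of a block and a marker. With probability at least $1-e^{-ck}$, property $(*)$ holds for all of them, and we assume this from now on.

\medskip\noindent\textbf{2. Rectangles bounded by markers.}
Let $I$ be a block, let $w\lhd w'$ be markers, and let $Q=\{t\in I:w\lhd t\lhd w'\}$. We allow one of the two inequalities to be omitted.
Suppose that $Q$ contains no cell.
Removing the cells of $w$ and $w'$ from $I$ leaves at most three blocks.
A cell of one of these blocks that meets $Q$ is not contained in $Q$, so it is split by $w$ or by $w'$.
It must be exceptional for that block and marker, since otherwise $(*)$ would give a cell inside $Q$.
Hence $Q$ meets at most $2+6k(k+1)\le7k^2$ cells.

\medskip\noindent\textbf{3. General rectangles.}
Removing the markers cuts $([Nm],\lhd)$ into intervals, which we call \emph{gaps}.
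A gap contains no cell, as it contains no marker. By Step~2, it meets at most $7k^2$ cells.

Let $Q=I\cap J$ be a rectangle containing no cell, where $J$ is the interval for $\lhd$.
If $J$ contains no marker, then $Q$ lies in a gap.
Otherwise, let $w,w'$ be the lowest and highest markers of $J$, and let $I'$ be the union of the cells contained in $I$.
Then $Q$ is covered by the two cells at the ends of $I$, the points $w,w'$, two gaps, and the set $\{t\in I':w\lhd t\lhd w'\}\subset Q$.
By Step~2, $Q$ meets at most $4+21k^2\le22k^2$ cells.
\end{proof}

\subsection{Comparing the discrete and the continuous models}

We can now compare the whole permutation with a sparse subpermutation. Set
\[
 r_{N,m}=\lambda(Nm)/\lambda(m)\in[1,N].
\]

\begin{proposition}\label{prop: comparison}
For all large $N$ and all $m\ge k$, with probability at least $1-e^{-ck}$, every set $\cP\subset[Nm]$ having between $1$ and $k^2$ elements in each cell satisfies
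\[
 k^{-7}r_{N,m}\le\Lambda(\cP)\le k^7r_{N,m}.
\]
\end{proposition}

\begin{proof}
We work on the event of Proposition~\ref{prop: rectangles}, and assume that the two-sided bound of Lemma~\ref{lem: concentration} holds for $[Nm]$ and for each cell.
Let $D\ge1$ be the maximal length of a sequence of cells $B_1\prec\dots\prec B_D$.

Suppose that a chain meets $23k^2j$ cells. Keep one element in each of these cells, and cut the result into $j$ consecutive groups of size $23k^2$.
A group with endpoints $s\prec t$ lies in the rectangle $\{u:s\preceq u\preceq t\}$, which therefore contains a cell.
The $j$ cells so obtained are ordered by $\prec$, so $j\le D$.
Consequently, every chain meets at most $23k^2(D+1)\le46k^2D$ cells.

Concatenating chains for the lower bounds, and summing over cells for the upper bounds, we get
\[
 D\,\frac{\lambda(m)}{4k}\le\Lambda_{Nm}\le46k^2D\cdot3k\lambda(m)
 \qquad\text{and}\qquad D\le\Lambda(\cP)\le46k^4D .
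\]
The first pair of inequalities gives $r_{N,m}/(552k^4)\le D\le12k^2r_{N,m}$, and the second pair concludes the proof.
\end{proof}

For a finite set $\cP\subset(0,1)$, let $\Gamma(\cP)$ be the maximal length of a sequence $u_1<\dots<u_\ell$ in $\cP$ with $\cZ^{u_i}_{u_{i+1}}<0$ for all $i<\ell$. Here \eqref{eq: SDE} is driven by an unconditioned Brownian motion.
We say that $\cP$ is \emph{$N$-spread} if each interval $((j-1)/N,j/N]$, $j\in[N]$, contains between $1$ and $k^2$ of its points.

\begin{theorem}\label{th: exponent}
For every admissible model, the limit $\alpha=\lim_{n\to\infty}\log\lambda(n)/\log n$ exists, and it depends only on $(\rho,q)$.
Moreover, for all large $N$ and every deterministic $N$-spread set $\cP$,
\begin{equation}\label{eq: continuous bound}
 \bP\big(k^{-21}N^\alpha\le\Gamma(\cP)\le k^{21}N^\alpha\big)\ge1-2e^{-ck}.
\end{equation}
\end{theorem}

\begin{proof}
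Fix a large $N$ and an $N$-spread set $\cP$, and let $\cP_m=\{\lceil Nmu\rceil:u\in\cP\}$.
By (F1), $\cZ^u_v\ne0$ almost surely for fixed $u<v$.
So Lemma~\ref{lem: invariance} shows that $\Lambda(\cP_m)$ converges in law to $\Gamma(\cP)$ as $m\to\infty$.
These variables are integer-valued, so the convergence holds in total variation.
By Proposition~\ref{prop: comparison}, for all large $m$,
\begin{equation}\label{eq: ratio bound}
 \bP\big(k^{-7}r_{N,m}\le\Gamma(\cP)\le k^7r_{N,m}\big)\ge1-2e^{-ck}>\tfrac12 .
\end{equation}
Any two of these events intersect, and therefore
\begin{equation}\label{eq: ratios agree}
 r_{N,m}\le k^{14}r_{N,m'}\qquad\text{for all large } m,m'.
\end{equation}
Let $r^-_N$ and $r^+_N$ be the lower and upper limits of $r_{N,m}$ as $m\to\infty$.
Multiplying the ratios $r_{N,m}$ over $m=1,N,N^2,\dots$ and using that $\lambda$ is non-decreasing, we find
\[
 \frac{\log r^-_N}{\log N}\le\liminf_{n\to\infty}\frac{\log\lambda(n)}{\log n}\le\limsup_{n\to\infty}\frac{\log\lambda(n)}{\log n}\le\frac{\log r^+_N}{\log N}.
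\]
By \eqref{eq: ratios agree}, the two extreme terms differ by at most $14\log k/\log N$. Letting $N\to\infty$ shows that $\alpha$ exists.

Returning to a fixed $N$, we now know that $r^-_N\le N^\alpha\le r^+_N$.
By \eqref{eq: ratios agree}, $k^{-14}N^\alpha\le r_{N,m}\le k^{14}N^\alpha$ for large $m$, so \eqref{eq: ratio bound} implies \eqref{eq: continuous bound}.
Finally, \eqref{eq: continuous bound} determines $\alpha$ from the laws of the variables $\Gamma(\cP)$, which depend only on $(\rho,q)$.
\end{proof}

Thanks to Example~\ref{ex: skew}, this defines $\alpha(\rho,q)$ on all of $(-1,1)\times(0,1)$.

\begin{proof}[Proof of Theorem~\ref{th: universal}]
Combine $\lambda(n)=n^{\alpha+o(1)}$ with Lemma~\ref{lem: concentration}, applied with $\lceil n^{\varepsilon/2}\rceil$ in place of $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th: main}(i)]
Let $\cP=\{U_1,\dots,U_n\}$ be as in (F2), and let $N=\lfloor n/\log^2n\rfloor$.
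By binomial tail bounds, $\cP$ is $N$-spread with probability at least $1-e^{-c\log^2n}$.
It is contained in $[n^{-3},1-n^{-3}]$ with probability at least $1-2n^{-2}$.
Condition on a set $\cP$ with both properties.
By (F2), $\LIS(\sigma_n)$ is the functional $\Gamma(\cP)$, evaluated on the increments of the excursion in $[n^{-3},1-n^{-3}]$.
By Lemma~\ref{lem: excursion}, these increments have a density at most $n^C$ with respect to Brownian increments.
So \eqref{eq: continuous bound} shows that $k^{-21}N^\alpha\le\LIS(\sigma_n)\le k^{21}N^\alpha$, except with probability $2n^Ce^{-ck}=o(n^{-2})$.
As $k\sim\log^2n$ and $\alpha\in[0,1]$, the claim follows.
\end{proof}

\subsection{Properties of the exponent}

By Theorem~\ref{th: exponent}, we may study $\alpha$ on the skew walks of Example~\ref{ex: skew}, and we do so in this section.
The next three propositions complete the proof of Theorem~\ref{th: main}.

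\begin{proposition}
We have $1/2\le\alpha(\rho,q)<1$.
\end{proposition}

\begin{proof}
The times $s\in[n]$ such that $Z^s_t<0$ for all $t\in(s,n]$ form a chain.
Each $s$ has this property with probability at least $c/\sqrt n$, so $\lambda(n)\ge c\sqrt n$.

For the upper bound, cut $[3n]$ into three intervals $I_1<I_2<I_3$ of length $n$, and let $K=\lceil C_1\sqrt n\rceil$.
For $i\in\{1,3\}$, let $E_i$ be the event that $\Lambda(I_i)\ge\lambda(n)/2$ and that no line moves by more than $K$ during $[(i-1)n,in]$.
By Lemmas~\ref{lem: displacement} and~\ref{lem: concentration}, $\bP(E_i)\ge c_0/2$ if $C_1$ is large.
Let $E_2=\{\Phi_{n,2n}(-K)\ge K\}$. By Lemma~\ref{lem: invariance} and (F1), $\bP(E_2)\ge c$ for large $n$.

These three events are independent.
On their intersection, $Z^s_t\ge0$ for all $s\in I_1$ and $t\in I_3$. Then no chain meets both $I_1$ and $I_3$, and so $\Lambda_{3n}\le\sum_i\Lambda(I_i)-\lambda(n)/2$.
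Taking expectations, $\lambda(3n)\le(3-c)\lambda(n)$ for large $n$, whence $\alpha<1$.
\end{proof}

\begin{proposition}
For each $n$, the mean $\lambda(n)$ is non-increasing in $q$ and non-decreasing in $\rho$. Hence so is $\alpha$.
\end{proposition}

\begin{proof}
Changing a coin from tails to heads increases the step pointwise. This raises all lines, and can only destroy chains. Monotonicity in $q$ follows.

For $\rho$, we increase the correlation of one step $f_u$ at a time.
Condition on all other steps and on the coin of $f_u$, so that only its increment $(x,y)$ is random.
A given sequence $t_1<\dots<t_\ell$ is a chain if and only if $Z^{t_i}_{t_{i+1}}<0$ for all $i<\ell$.
At most one of these conditions involves $f_u$. It is an upper bound on a single value $f_u(z)$, where $z$ is fixed by the conditioning.
Now $f_u(z)$ is either a non-increasing function of $x$ alone, or a non-decreasing function of $y$ alone.
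Sorting the sequences according to these two cases, we can write
\[
 \Lambda_n=L(x,y)=\max\{F(x),G(y)\},
\]
with $F$ non-decreasing and $G$ non-increasing. It follows that
\[
 L(1,1)+L(-1,-1)\ge L(1,-1)+L(-1,1).
\]
Indeed, $L(1,-1)$ equals one of the two terms on the left, and $L(-1,1)$ is at most each of them.
Therefore $\sum_{x,y}\frac14(1+\rho xy)L(x,y)$ is non-decreasing in $\rho$.
\end{proof}

\begin{proposition}
The function $\alpha$ is continuous.
\end{proposition}

\begin{proof}
Let $\theta=(\rho,q)$ range over a compact subset of $(-1,1)\times(0,1)$.
We first check that the threshold for $N$ and the constant $c$ in \eqref{eq: continuous bound} can be chosen uniformly.
They depend only on the constants in Lemmas~\ref{lem: displacement}--\ref{lem: coalescence} and~\ref{lem: absorb}, for the model and its dual.
The set of possible steps does not depend on $\theta$. Their probabilities, and the increments of $S$, are continuous in $\theta$ and bounded away from $0$ and $\infty$.
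This handles all constants except those obtained from Lemma~\ref{lem: invariance}, namely in \eqref{eq: contraction} for large $g$, and $c_1$ in Lemma~\ref{lem: absorb}.
By Remark~\ref{rem: arrays}, Lemma~\ref{lem: invariance} remains true along convergent sequences of parameters. So these constants are also uniform, by compactness.

Now let $\theta_j\to\theta$. Fix a large $N$ and an $N$-spread set $\cP$.
Choose $m_j\to\infty$ so that, under $\theta_j$, the laws of $\Lambda(\cP_{m_j})$ and $\Gamma(\cP)$ are within $1/j$ in total variation.
By Remark~\ref{rem: arrays}, the law of $\Gamma(\cP)$ under $\theta_j$ then converges to its law under $\theta$.
For large $j$, the two intervals given by \eqref{eq: continuous bound} for $\theta_j$ and $\theta$ must thus intersect. Hence
\[
 \limsup_{j\to\infty}|\alpha(\theta_j)-\alpha(\theta)|\le42\log k/\log N ,
\]
and we let $N\to\infty$.
\end{proof}

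\section{Computing the exponent for bipolar models}
\label{sec: exact}

In this section we consider a bipolar model (Example~\ref{ex: bipolar}) such that
\begin{equation}\label{eq: solvable}
 p_{i,j}=0\qquad\text{for } j\ge2 .
\end{equation}
Such models exist for every $\rho\in(-1,0)$.
Indeed, for $\xi\in[0,1)$ and $l\ge1$, give $\fd,f_{1,1},f_{0,1},f_{l,0}$ probabilities proportional to $1,\xi,1-\xi,(1-\xi)/l$. Then
\[
 \rho=-\frac{1+\xi}{\sqrt{2(1+\xi+l(1-\xi))}},
\]
which covers $(-1,-1/\sqrt{2l+2}\,]$ as $\xi$ varies.
By \eqref{eq: curve} and Theorem~\ref{th: exponent}, Theorem~\ref{th: exact} therefore follows from the next result.

\begin{theorem}\label{th: solvable}
Assume \eqref{eq: solvable}, and let $\beta=\frac1\pi\arccos\rho\in(1/2,1)$. Then $\lambda(n)\asymp n^{1/(2\beta)}$.
\end{theorem}

We write $P_j(u)=\sum_ip_{i,j}u^{i+1}$ for $j\in\{0,1\}$, so that $P_1(1)=p$ and $P_0(1)=1-2p$.

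\subsection{A stationary height function}

A \emph{height function} is a map $h:\bZ\to\bZ$ that is strictly increasing on $(-\infty,0]$.
A step $f$ transforms it into the height function $h'$ given by
\begin{equation}\label{eq: update}
 h'(z)=\max_{f(v)=z}h(v)\quad\text{for } z\ne0,\qquad
 h'(0)=\max\Big\{h'(-1)+1,\ \max_{f(v)=0}h(v)\Big\},
\end{equation}
where $\max\emptyset=-\infty$.
By \eqref{eq: solvable}, every $z\ne0$ has a preimage, and this preimage is unique if $z<0$.
We encode the increments of $h$ by
\[
 a_l=h(1-l)-h(-l)\ge1,\qquad b_l=h(l)-h(l-1)-1\in\bZ,\qquad l\ge1 .
\]
From \eqref{eq: update}, the increments of $h'$ are as follows:
\begin{equation}\label{eq: table}
\begin{array}{c|l|l}
 \text{step}&(a'_1,a'_2,\dots)&(b'_1,b'_2,\dots)\\\hline
 \fd&(1+b_1^+,\ a_1,\ a_2,\dots)&(b_2-b_1^-,\ b_3,\ b_4,\dots)\\
 f_{i,0}&(a_1+\dots+a_{i+1},\ a_{i+2},\dots)&(b_1,\ b_2,\dots)\\
 f_{i,1}&(1,\ a_{i+2},\ a_{i+3},\dots)&(a_1+\dots+a_{i+1}-2,\ b_1,\ b_2,\dots)
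\end{array}
\end{equation}
Suppose that all the $a_l$ and $b_l$ are independent, and distributed like two variables $a$ and $b$ respectively. For $|s|=|t|=1$, set
\[
 \phi(s)=\bE[s^a],\qquad\chi_+(t)=\bE[t^b\One{b\ge1}],\qquad\chi_-(t)=\bE[t^b\One{b\le0}],\qquad\chi=\chi_++\chi_- .
\]
After an independent random step, \eqref{eq: table} gives
\begin{equation}\label{eq: joint}
 \bE\big[s^{a_1'}t^{b_1'}\big]=ps\big(\chi_+(s)+\chi_-(t)\big)\chi(t)+P_0(\phi(s))\chi(t)+st^{-2}P_1(\phi(t)).
\end{equation}

\begin{proposition}\label{prop: stationary}
There are laws for $a$ on $\{1,2,\dots\}$ and for $b$ on $\bZ$ such that, with $\kappa=p(1+\chi_-(1))$,
\begin{align}
 \phi(s)&=P_0(\phi(s))+ps\chi_+(s)+\kappa s,\label{eq: fixed 1}\\
 \kappa\chi(t)&=t^{-2}P_1(\phi(t))+p\chi(t)\chi_-(t).\label{eq: fixed 2}
\end{align}
The corresponding product law of the increments is stationary.
\end{proposition}

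\begin{proof}
If \eqref{eq: fixed 1} and \eqref{eq: fixed 2} hold, the right-hand side of \eqref{eq: joint} equals $\phi(s)\chi(t)$.
In each row of \eqref{eq: table}, the entries $a'_l,b'_l$ with $l\ge2$ are old increments of the same type that were not used to form $(a'_1,b'_1)$.
Stationarity follows, and it remains to solve the equations.

\medskip\noindent\textbf{1. Truncation.}
Fix $L\ge2$. Given laws for $a$ on $[1,L]$ and for $b$ on $[-L,L]$, take the marginal laws of $a_1'$ and $b_1'$, and move the mass outside these intervals to the nearest endpoint.
This is a continuous self-map of a product of two simplices, so it has a fixed point by Brouwer's theorem.
Setting $t=1$ or $s=1$ in \eqref{eq: joint}, the two marginals before truncation have generating functions
\[
 P_0(\phi(s))+ps\chi_+(s)+\kappa s\qquad\text{and}\qquad(1-\kappa)\chi(t)+p\chi(t)\chi_-(t)+t^{-2}P_1(\phi(t)).
\]
So at the fixed point, \eqref{eq: fixed 1} and \eqref{eq: fixed 2} hold for all coefficients of degree in $(-L,L)$, with some $\kappa=\kappa_L\in[p,2p]$.

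Let $L\to\infty$ along a subsequence such that $\kappa_L$ and all coefficients converge.
We obtain $\kappa\in[p,2p]$ and two measures of mass at most $1$, whose generating functions we still call $\phi,\chi$.
By Fatou's lemma, \eqref{eq: fixed 1} and \eqref{eq: fixed 2} hold coefficientwise with $\ge$ in place of $=$.

\medskip\noindent\textbf{2. No mass is lost.}
Let $u=\phi(1)$ and $v=\chi(1)$. Summing the coefficients gives
\begin{equation}\label{eq: masses}
 u\ge P_0(u)+p\chi_+(1)+\kappa\qquad\text{and}\qquad\kappa v\ge P_1(u)+pv\chi_-(1).
\end{equation}
In particular $u>0$, and then $v>0$. Eliminating $\kappa$, we find
\[
 1\ge\frac{P_0(u)}u+\frac{pv}u+\frac{P_1(u)}{uv}=\bE\big[u^{-x(f)}v^{-y(f)}\big].
\]
By (R1) and Jensen's inequality, the right-hand side is at least $1$, with equality only if $u=v=1$.
So both measures are probability laws, and both inequalities in \eqref{eq: masses} are equalities.
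Hence so are all the coefficientwise inequalities. The value of $\kappa$ follows from \eqref{eq: fixed 2} at $t=1$.
\end{proof}

\subsection{The tail of the increments}

\begin{proposition}\label{prop: tail}
The law of $a$ in Proposition~\ref{prop: stationary} satisfies $1-\phi(r)\asymp(1-r)^\beta$ for $r\in[0,1)$.
\end{proposition}

\begin{proof}
For $|s|\le1$, set
\[
 A(s)=1-\phi(s),\qquad B(s)=2-s-\bE\big[s^{b^-}\big].
\]
These functions are continuous on the closed unit disc and analytic inside. They have real coefficients and vanish at $1$.
Elsewhere their real parts are positive; for $A$, this is because $\bP(a=1)\ge\kappa>0$.
We use principal logarithms, so that $\arg A$ and $\arg B$ lie in $(-\pi/2,\pi/2)$.

\medskip\noindent\textbf{1. A relation on the unit circle.}
For $|s|=1$, let
\[
 w=s\big(\kappa/p-\chi_-(s)\big)=s\big(2-\bE\big[\bar s^{\,b^-}\big]\big)=1+s\overline{B(s)}.
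\]
The middle expression shows that $w\ne0$.
Equation \eqref{eq: fixed 2} reads $ps\chi(s)=P_1(\phi(s))/w$, and \eqref{eq: fixed 1} reads $\phi(s)=P_0(\phi(s))+ps\chi(s)+pw$. Hence
\[
 H(\phi(s),w)=0,\qquad\text{where}\quad H(u,w)=P_0(u)+pw+\frac{P_1(u)}w-u .
\]
Since the driving walk is centered, $H$ and its gradient vanish at $(1,1)$.
By \eqref{eq: covariances}, the second derivatives there are $H_{uu}=\varsigma_x^2$, $H_{uw}=\rho\varsigma_x\varsigma_y$ and $H_{ww}=\varsigma_y^2$.
Write $A=A(s)$ and $W=s\overline{B(s)}$, and recall that $\rho=\cos\pi\beta$. As $s\to1$, Taylor's formula gives
\[
 \big(\varsigma_yW-e^{\mathrm i\pi\beta}\varsigma_xA\big)\big(\varsigma_yW-e^{-\mathrm i\pi\beta}\varsigma_xA\big)=\cO\big((|A|+|W|)^3\big).
\]
One factor has modulus at least $c(|A|+|W|)$, so the other is $\cO((|A|+|W|)^2)$.
It follows that $|A|\asymp|B|$ near $s=1$, and hence on the whole circle.
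Moreover, by continuity, there is a fixed $\beta'\in\{\beta,-\beta\}$ such that $\varsigma_yW/(\varsigma_xA)=e^{\mathrm i\pi\beta'}+\cO(|A|)$ for $s=e^{\mathrm i\theta}$, $\theta\downarrow0$.
Taking arguments,
\begin{equation}\label{eq: argument}
 \arg A(e^{\mathrm i\theta})+\arg B(e^{\mathrm i\theta})=-\pi\beta'+\cO\big(|A(e^{\mathrm i\theta})|+\theta\big)\qquad\text{as }\theta\downarrow0 .
\end{equation}
No multiple of $2\pi$ appears, since the left-hand side lies in $(-\pi,\pi)$ and $|\beta'|<1$.

\medskip\noindent\textbf{2. From arguments to moduli.}
The analytic function $\log A-\log B$ has a bounded imaginary part, so it belongs to the Hardy space $H^2$.
Its real part is thus the Poisson integral of its boundary values, which are bounded by Step~1.
Hence $A(r)\asymp B(r)$ for $r\in[0,1)$.

Next, consider
\[
 \Psi(s)=\log A(s)+\log B(s)-2\beta'\log(1-s).
\]
Its imaginary part is bounded, with odd boundary values $\psi(\theta)=\operatorname{Im}\Psi(e^{\mathrm i\theta})$.
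Since $\arg(1-e^{\mathrm i\theta})=(\theta-\pi)/2$ for $\theta\in(0,\pi]$, \eqref{eq: argument} gives $\psi(\theta)=\cO(|A(e^{\mathrm i\theta})|+|\theta|)$.
By the Schwarz integral formula,
\begin{equation}\label{eq: Schwarz}
 \big|\log A(r)-\beta'\log(1-r)\big|\le C+|\Psi(r)|\le C+C\int_{-\pi}^\pi\frac{|A(e^{\mathrm i\theta})|+|\theta|}{|\theta|+1-r}\,\mathrm d\theta .
\end{equation}
As $A(e^{\mathrm i\theta})\to0$ when $\theta\to0$, the right-hand side is $o(|\log(1-r)|)$ as $r\uparrow1$.
So $A(r)=(1-r)^{\beta'+o(1)}$, and $\beta'=\beta$ because $A$ is bounded. In turn,
\[
 |A(e^{\mathrm i\theta})|\le\bE\big[\min(2,a|\theta|)\big]\le CA(e^{-|\theta|})\le C|\theta|^{\beta/2}.
\]
The right-hand side of \eqref{eq: Schwarz} is therefore bounded, which concludes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{th: solvable}}

Let $h_0$ be a height function with $h_0(0)=0$ and with the stationary increments of Proposition~\ref{prop: stationary}, independent of the steps.
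Let $h_t$ be obtained from $h_{t-1}$ by applying $f_t$.
By \eqref{eq: update}, the height is non-decreasing along every line:
\begin{equation}\label{eq: monotone}
 h_s(z)\le h_t(\Phi_{s,t}(z))\qquad\text{for } 0\le s\le t,
\end{equation}
with equality if the line stays negative.
We write $a_l,b_l$ for the increments of $h_n$, which have the stationary law.

\medskip\noindent\textbf{Upper bound.}
If $s\prec t$, then $h_s(0)\le h_t(Z^s_t)<h_t(0)$.
So $\Lambda_n$ is at most the number of distinct values of $h_t(0)$, $t\in[n]$.

Let $K=\lceil C_1\sqrt n\rceil$, with $C_1$ so large that the event of Lemma~\ref{lem: displacement} for $m=n$ has probability at least $3/4$.
On this event, the line $z_t=\Phi_{0,t}(-2K)$ stays in $[-3K,-K]$. Hence, for $t\in[n]$,
\[
 h_n(-3K)\le h_n(z_n)=h_t(z_t)<h_t(0)\le h_n(Z^t_n)\le\max_{|z|\le K}h_n(z),
\]
and therefore
\[
 \Lambda_n\le\Sigma:=\sum_{l=1}^{3K}a_l+\sum_{l=1}^K(1+b_l^+).
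\]
By stationarity and the first row of \eqref{eq: table}, we have $p\,\bE[1-r^{1+b^+}]\le1-\phi(r)$ for $r\in[0,1]$.
Using that $x\mapsto1-e^{-x}$ is subadditive, and then Proposition~\ref{prop: tail}, we get for $\ell\ge1$:
\[
 \bP(\Sigma\ge\ell)\le2\,\bE\big[1-e^{-\Sigma/\ell}\big]\le CK\big(1-\phi(e^{-1/\ell})\big)\le CK\ell^{-\beta}.
\]
Thus $\bP(\Lambda_n\ge\ell)\le1/2$ for some integer $\ell\le Cn^{1/(2\beta)}$.
The first claim of Lemma~\ref{lem: concentration} then gives $\lambda(n)\le2\ell$.

\medskip\noindent\textbf{Lower bound.}
We claim that for all $t\ge0$ and $z\in\bZ$, there are $v\in\bZ$ and a possibly empty chain $t_1\prec\dots\prec t_\ell$ in $[t]$ such that
\begin{equation}\label{eq: ancestry}
 h_t(z)=h_0(v)+\ell,\qquad\Phi_{0,t}(v)\le z,\qquad\text{and}\quad Z^{t_\ell}_t\le z\ \text{ if }\ell\ge1 .
\end{equation}
This is clear for $t=0$, and we proceed by induction.
If $h_{t+1}(z)=h_t(z')$ for some $z'$ with $f_{t+1}(z')=z$, we keep the point $v$ and the chain associated with $(t,z')$.
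This case includes all $z\ne0$.
Otherwise, $z=0$ and $h_{t+1}(0)=h_{t+1}(-1)+1$.
We then take the point and the chain just found for $(t+1,-1)$, and append $t+1$ to the chain. This is allowed because $Z^{t_\ell}_{t+1}\le-1$, and the claim follows.

Let $K=\lfloor\varepsilon\sqrt n\rfloor$, with $\varepsilon>0$ small and $n$ large.
By Lemma~\ref{lem: coalescence} for the dual model, $f_1^*\circ\dots\circ f_n^*$ is constant on $[-K,K]$ with probability at least $3/4$.
On this event, \eqref{eq: duality} shows that $\Phi_{0,n}$ takes no value in $[-K,K-1]$.
So the point $v$ given by \eqref{eq: ancestry} for $(n,0)$ satisfies $\Phi_{0,n}(v)<-K$.
By \eqref{eq: monotone}, $h_0(v)\le h_n(-K)$, and hence
\[
 \Lambda_n\ge h_n(0)-h_0(v)\ge a_1+\dots+a_K .
\]
By Proposition~\ref{prop: tail}, for $\ell\ge1$,
\[
 \bP(a_1+\dots+a_K\le\ell)\le e\,\phi(e^{-1/\ell})^K\le\exp\big(1-cK\ell^{-\beta}\big).
\]
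This is at most $1/4$ if $\ell$ is a small enough multiple of $K^{1/\beta}$.
So $\Lambda_n\ge cn^{1/(2\beta)}$ with probability at least $1/2$.
This proves Theorem~\ref{th: solvable}, and with it Theorem~\ref{th: exact}.\qed

\appendix

\section{Two facts about the continuous model}

\begin{proof}[Proof of Lemma~\ref{lem: invariance}]
Let $Z$ be one of the lines, and let $M=S(Z)$.
The processes $X/\varsigma_x$, $Y/\varsigma_y$ and $M$ are martingales with bounded increments.
After diffusive rescaling, they are thus jointly tight with bounded moments, for all the lines together.
Every subsequential limit is a continuous martingale in its own filtration. By L\'evy's characterization, its first two coordinates $(\cX,\cY)$ form a Brownian motion of correlation $\rho$ in this filtration.

By (R2), uniformly over the possible steps,
\begin{equation}\label{eq: increments}
 S(f(z))-S(z)=\begin{cases}(1-q)\,y(f)/\varsigma_y+o(1)&\text{as } z\to+\infty,\\-q\,x(f)/\varsigma_x+o(1)&\text{as } z\to-\infty.\end{cases}
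\end{equation}
Together with (R3), this shows that the variance of $S(f(z))$ is bounded below, uniformly in $z$.

For $\varepsilon>0$, let $g$ be a smooth convex function with $|g'|\le3\varepsilon\sqrt m$, and with $g''=1$ on $[-2\varepsilon\sqrt m,2\varepsilon\sqrt m]$.
For large $m$, each step taken while $|M|\le\varepsilon\sqrt m$ increases the submartingale $g(M)$ by at least $c$ in conditional mean.
The total mean increase over $tm$ steps is at most $C\varepsilon m\sqrt t$.
So the expected number of such steps is at most $C\varepsilon m\sqrt t$.

It follows that the limit $\cM$ of $M$ spends no time at $0$ after its starting time, and that steps near $0$ contribute negligibly to the predictable brackets.
By \eqref{eq: increments}, the brackets of $\cM$ with itself, $\cX$ and $\cY$ are then those of the stochastic integral in \eqref{eq: SDE natural}.
The difference between $\cM$ and this integral is a continuous martingale with zero bracket, so $\cM$ solves \eqref{eq: SDE natural}.
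By (F1), each limit $\cM$ is the strong solution driven by $(\cX,\cY)$, which identifies the joint law.
\end{proof}

\begin{remark}\label{rem: arrays}
The proof is unchanged if, at scale $m$, we use the skew walk with parameters $(\rho_m,q_m)\to(\rho,q)\in(-1,1)\times(0,1)$, or its dual.
Indeed, the bounds on increments and variances are then uniform in $m$, and \eqref{eq: increments} holds without error term for $|z|\ge2$.
\end{remark}

\begin{lemma}\label{lem: excursion}
For $\varepsilon\in(0,1/4)$, the increments on $[\varepsilon,1-\varepsilon]$ of the excursion in (F2) have a density at most $\varepsilon^{-C}$ with respect to those of a Brownian motion of correlation $\rho$.
\end{lemma}

\begin{proof}
Choose linear coordinates in which the Brownian motion $W$ is standard. The quadrant becomes a wedge $V$, of angle $\pi/d$ say.
Let $u$ be the positive harmonic function on $V$ that vanishes on the boundary and is homogeneous of degree $d$. Set
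\[
 g_\varepsilon(z)=\varepsilon^{-d-1}u(z)e^{-|z|^2/(2\varepsilon)}.
\]
Up to a constant, this is the entrance density from the apex for Brownian motion killed on leaving $V$.
By the standard description of the cone excursion (see \cite[Section~3]{MS19} and \cite{DW20}), the increments in question have density
\[
 C\int_Vg_\varepsilon(z)\,\One{z+W([0,1-2\varepsilon])\subset V}\;g_\varepsilon(z+W_{1-2\varepsilon})\,\mathrm dz
\]
with respect to the law of $W$, where $C$ does not depend on $\varepsilon$.
This is at most $C\|g_\varepsilon\|_1\|g_\varepsilon\|_\infty\le C\varepsilon^{-d-1}$.
\end{proof}

\end{document}
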